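\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Finite orbits of \'etale correspondences are effectively bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A correspondence on an algebraic variety generates an equivalence relation.
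The generic class is finite exactly when the invariant rational functions
form a subfield of finite index, but without a bound on the index, this
criterion cannot be tested. We prove a computable bound for \'etale
correspondences on smooth quasi-projective varieties of any dimension. It
depends only on the degree of the correspondence, the dimension, and the
residue field and Betti numbers at one prime of good reduction. It follows
that finiteness of the generic class is decidable over $\overline{\Q}$.

The main ingredient is a theorem about finite graphs. A connected,
vertex-transitive graph of bounded valency has bounded size if some symmetry
fixes a vertex and has few periodic points on the graph and on its quotients.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Our setting is that of Koll\'ar's article on finite equivalence relations
\cite{Kollar} and the articles of Krishnamoorthy \cite{Krishnamoorthy} and
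Bella\"iche \cite{Bellaiche} on correspondences. For groups of Lie type we
follow \cite{GLS,MT}, and we use the classification of finite simple groups.

Let $U$ be a connected, smooth, quasi-projective scheme over a field or a
discrete valuation ring of characteristic zero. An \emph{\'etale
correspondence} on $U$ is a pair of finite \'etale morphisms
$\phi,\psi:Z \to U$ over the base. Its \emph{degree} is
$\deg \phi + \deg \psi$. The scheme $Z$ may be disconnected, so a finite
list of correspondences counts as one. The rule $\phi(z) \sim \psi(z)$
generates an equivalence relation on geometric points, whose classes are
called \emph{orbits}. We write $N$ for the size of the orbit of a generic
point. If $L$ is the function field of $U$ and
$$K = \{f \in L \mid \phi^*f = \psi^*f\},$$
then $N = [L:K]$ (Lemma~\ref{l:core}). For instance, suppose that
$U = \Spec R$ and that $R$ is finite \'etale over subalgebras
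$R_1,\dots,R_k$. If $Z$ is the disjoint union of the schemes
$\Spec (R \otimes_{R_i} R)$, then $K$ is the intersection of the fraction
fields of the $R_i$.

The problem is to decide whether $N$ is finite. Iterating the correspondence
confirms a finite orbit, but it cannot confirm an infinite one unless we know
when to stop. Pakovich \cite{Pakovich} identifies the lack of such a bound as
the main obstacle in the intersection problem for function fields. The test
of Piene and Shapiro \cite{PieneShapiro} applies once a bound is prescribed.
For \'etale correspondences, bounds are available in two extreme cases. If
$Z$ is a union of graphs of automorphisms, then $N$ is the order of a group,
and Minkowski's method of reduction modulo a prime applies, as in the work of
Bass and Lubotzky \cite{BL}. (For birational automorphisms, see
\cite{PS,Birkar}.) If $U$ is a hyperbolic curve, then the Hurwitz formula
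applies; see Mochizuki \cite{Mochizuki}. For $U$ of log general type, the
volume bound of Hacon, McKernan, and Xu \cite{HMX} plays the same role. In
general no group acts on $U$ and the volume is zero, and we know of no
earlier bound.

We solve the problem for all \'etale correspondences, with no assumption of
properness or positivity.

\begin{theorem}
There is a computable function $B$ with the following property. Let $\cO$ be
the ring of integers of a finite unramified extension of $\Q_p$, where
$p \ge 5$, and let $\F_q$ be its residue field. Let $U$ be a connected,
smooth, quasi-projective $\cO$-scheme of relative dimension $n \ge 1$ with
$U(\F_q) \ne \emptyset$. Suppose that the compactly supported Betti numbers
of its geometric special fiber have sum at most $\beta$. Then for every
\'etale correspondence on $U$ of degree $d$, either $N$ is infinite or
$$N \le B(d,\,\beta q^{n^2+n}).$$
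\label{th:main}
\end{theorem}

\begin{corollary}
There is an algorithm which takes an \'etale correspondence on a connected,
smooth, quasi-projective variety over $\overline{\Q}$, decides whether $N$ is
finite, and computes $N$ if it is.
\label{c:decide}
\end{corollary}

The bound does not involve the degrees or heights of the polynomials that
define $\phi$ and $\psi$. On the other hand, the \'etale hypothesis is
essential to our proof. We do not settle the problem for ramified
correspondences; see Section~\ref{s:questions}.

Two examples on the multiplicative group show what the bound must depend on.
First, let $U = \Gm$ over $\Z_p$, let $\zeta$ be a root of unity of order
$p^e-1$, and let $Z$ be $\Gm$ over $\Z_p[\zeta]$. Put $\phi(x) = x$ and
$\psi(x) = \zeta x$. Theorem~\ref{th:main} applies with $d = 2e$, and
$N = p^e-1$. So the bound has to grow with both $d$ and $q$.

Second, let $\zeta$ have order $p^e$, take $\Z_p[\zeta]$ as the base, and let
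$Z$ be the graph of $x \mapsto \zeta x$. Now $d = 2$ and the special fiber
does not depend on $e$, while $N = p^e$. Theorem~\ref{th:main} does not
apply, because the base is ramified.

\section{Correspondences}
\label{s:corr}

Let $k$ be the base field, or the fraction field of the base ring, and let
$\Omega$ be an algebraic closure of $L$. An $\Omega$-point of $U$ over the
generic point is a $k$-embedding $L \to \Omega$. Let $v$ be the inclusion and
let $V$ be its orbit, which consists of such embeddings. We make $V$ a simple
graph by joining $\phi(z)$ to $\psi(z)$ whenever $z \in Z(\Omega)$ and the
two points are distinct. This graph is connected, it has $N$ vertices, and
its valency is at most $d$.

\begin{lemma}
We have $N = [L:K]$. If $N$ is finite, then the compositum $E$ of the fields
$u(L)$ with $u \in V$ is Galois over $K$. The group $G = \Gal(E/K)$ acts
vertex-transitively on the graph $V$, and the stabilizer of $v$ is
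$H = \Gal(E/L)$.
\label{l:core}
\end{lemma}

\begin{proof}
The group $\Aut(\Omega/k)$ preserves adjacency and permutes the orbits. Let
$\Gamma$ be the stabilizer of $V$. Each $u \in V$ extends to an automorphism
of $\Omega$, which takes $v$ to $u$ and therefore lies in $\Gamma$. So
$\Gamma$ is transitive on $V$, with stabilizer $\Gal(\Omega/L)$. Its fixed
field consists of those $f \in L$ on which all $u \in V$ agree. This field is
$K$, because every component of $Z$ has a generic $\Omega$-point $z$ with
$\phi(z) = v$.

The elements of $V$ are $K$-embeddings, so $N \le [L:K]$. If $N$ is finite,
then each $f \in L$ is a root of $\prod_u (x-u(f)) \in K[x]$, so
$[L:K] \le N$ by the primitive element theorem. In this case $V$ is the set
of all $K$-embeddings of $L$ in $\Omega$, and the remaining claims follow.
\end{proof}

\begin{remark}
Lemma~\ref{l:core} is known. It is a form of Kuperberg's finiteness theorem
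for composita \cite[Theorem~4.1]{Kuperberg}, in which $\Gamma$ appears as a
finite union of double cosets. For curves, see also
\cite{Bellaiche,Krishnamoorthy}.
\end{remark}

Until the end of Section~\ref{s:frob}, we assume the hypotheses of
Theorem~\ref{th:main} and we assume that $N$ is finite. Let $W$ be the
normalization of $U$ in $E$.

\begin{lemma}
The map $W \to U$ is a finite \'etale Galois cover with group $H$, and the
action of $G$ on $E$ comes from an action on the $\cO$-scheme $W$.
\label{l:model}
\end{lemma}

\begin{proof}
For $u \in V$, let $W_u$ be the normalization of $U$ along $u:L \to E$. Let
$\Omega_u \subseteq \Omega$ be the union of the finite extensions of $u(L)$
in which the normalization of $U$ is \'etale. Suppose that $u = \phi(z)$ and
$u' = \psi(z)$, and let $Z'$ be the component of $Z$ that contains $z$.

Since $Z'$ is finite \'etale over $U$ in both ways, each of $\Omega_u$ and
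$\Omega_{u'}$ is the maximal extension of the function field of $Z'$ which is
unramified over $Z'$. The image of $Z'$ in $U \times_\cO U$ is closed and is
finite over both factors, and its function field is $u(L)u'(L) \subseteq E$.
So each of $W_u$ and $W_{u'}$ is the normalization of this image in $E$.

Because $V$ is connected, neither $\Omega_u$ nor $W_u$ depends on $u$. The
first fact gives $E \subseteq \Omega_v$, so $W \to U$ is \'etale. The second
gives the action, since $G$ permutes the models $W_u$ of $E$.
\end{proof}

\section{Frobenius}
\label{s:frob}

Let $\overline{W}$ and $\overline{U}$ be the geometric special fibers. They
are smooth and quasi-projective, although they may be disconnected. Let $F$
be the $q$-power Frobenius endomorphism of $\overline{W}$. It commutes with
$G$.

The first lemma is a standard variant of Minkowski's lemma; compare
\cite{BL,Poonen}.

\begin{lemma}
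The stabilizer in $G$ of a closed point $w \in \overline{W}$ acts faithfully
on the tangent space $T_w\overline{W}$.
\label{l:mink}
\end{lemma}

\begin{proof}
Let $\cO'$ be the ring of Witt vectors of $\overline{\F}_q$. The stabilizer
acts on the completed local ring $\cO'[[t_1,\dots,t_n]]$ of $W_{\cO'}$ at
$w$. This action is faithful, because the ring contains a local ring of $W$,
whose fraction field is $E$. Let $\nu$ be the monomial valuation with
$\nu(t_i) = 1$ and $\nu(p) = 2$.

Suppose that an element $g$ of prime order $r$ acts trivially on
$T_w\overline{W}$, and put $\Delta = g-1$. Then $\nu(\Delta t_i) \ge 2$, so
$\Delta$ raises $\nu$ by at least $1$. Choose $f$ with $\Delta f \ne 0$. In
the equation
$$0 = g^rf-f = r\Delta f + \sum_{j=2}^{r} \binom{r}{j}\Delta^j f,$$
the term $r\Delta f$ has smaller valuation than every other term. This is
clear if $r \ne p$. If $r = p$, it holds because $p$ divides the middle
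binomial coefficients and $p-1 > 2$. So the equation is impossible.
\end{proof}

Let $H \le G$ be any finite groups. We say that $h \in H$ is
\emph{$C$-sparse} if $h^m$ has at most $C^m$ fixed points on $G/Y$, for every
$m \ge 1$ and every subgroup $Y$ with $H \le Y \le G$.

\begin{lemma}
For the groups of Lemma~\ref{l:core}, some $h \in H$ is $C$-sparse with
$C = \beta q^{n^2+n}$.
\label{l:sparse}
\end{lemma}

\begin{proof}
Choose $w \in \overline{W}$ above a point of $U(\F_q)$. Then $Fw = hw$ for
some $h \in H$, and so $F^mw = h^mw$. Fix $m$ and $Y$, and let
$$P = \{(y,w') \in Y \times \overline{W}(\overline{\F}_q)
  \mid F^mw' = yw'\}.$$
We use \'etale cohomology with coefficients of characteristic zero. Each
$y^{-1}F^m$ is the Frobenius endomorphism of a twisted form of $\overline{W}$
over $\F_{q^m}$. Its number of fixed points is therefore its alternating trace
on $H_c^*(\overline{W})$ \cite[\S3]{DL}. Averaging over $y$, we find that
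$|P|/|Y|$ is the alternating trace of $F^m$ on
$$H_c^*(\overline{W})^Y \subseteq H_c^*(\overline{W})^H
  = H_c^*(\overline{U}).$$
The eigenvalues of $F$ on the last space have absolute value at most $q^n$
\cite{Deligne}. Thus
$$|P| \le \beta q^{mn}|Y|.$$

If $h^m$ fixes the coset $gY$, then $(g^{-1}h^mg,\,g^{-1}w) \in P$. Two
elements $g$ and $g'$ give the same pair only if $g'g^{-1}$ lies in the group
$I$ of elements that fix $w$ and commute with $h^m$. So $h^m$ fixes at most
$\beta q^{mn}|I|$ cosets.

On the twisted form with Frobenius $h^{-m}F^m$, both $w$ and the elements of
$I$ are defined over $\F_{q^m}$. By Lemma~\ref{l:mink}, $I$ embeds in
$\GL_n(\F_{q^m})$. Hence $|I| \le q^{mn^2}$.
\end{proof}

\begin{remark}
A $C$-sparse element of order $m$ gives $N \le C^m$. For a group of
automorphisms, $H$ is trivial and this is Minkowski's argument. For a general
correspondence, the difficulty is to bound $H$.
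\end{remark}

\section{Simple groups}
\label{s:simple}

Fix integers $d,C \ge 2$. From now on, \emph{bounded} means bounded by a
computable function of $d$ and $C$, and of any other parameters that we name.
Let $\pi$ be the set of primes up to $d$. We write $x_\pi$ and $x_{\pi'}$ for
the $\pi$-part of an integer $x$ and its complementary factor.

We will use Zsigmondy's theorem in this form: if $Q \ge 2$ and $k > 6$, then
the cyclotomic value $\Phi_k(Q)$ has a prime factor greater than $k$. With
the classification and the order formulas, it shows that the order of a
finite simple group is computably bounded in terms of its largest prime
divisor.

\begin{lemma}
For integers $y \ge 2$ and $i \ge 1$,
$$(y^i-1)_\pi \le i\,y^{d!}.$$
There is a bounded $\rho_0$ such that, if $\rho \ge \rho_0$, then the number
of $\F_Q$-points of a simple algebraic group of classical type and rank
$\rho$ has $\pi'$-part at least $Q^{\rho^2/16}$.
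\label{l:arith}
\end{lemma}

\begin{proof}
If $r \in \pi$ does not divide $y$, then $y^{d!}$ is $1$ modulo $r$, and
modulo $4$ when $r = 2$. So the $r$-part of $y^{d!\,i}-1$ equals that of
$i(y^{d!}-1)$. This proves the inequality. It follows that
$(y^i-1)_{\pi'} \ge y^{i/2}$ for all $i$ beyond a bounded threshold. The
number of points in the second claim is divisible by
$\prod_{i \le \rho/2}(Q^{2i}-1)$, so we can take $y = Q^2$.
\end{proof}

Write a classical simple group of rank $r \ge 5$ as
$T = \bG^\sigma/Z(\bG^\sigma)$. Here $\bG$ is simple and simply connected
over $\overline{\F}_\ell$, and $\sigma$ is the Frobenius map of a form of
$\bG$ over $\F_Q$, where $Q = \ell^f$. The center $Z(\bG^\sigma)$ has order
at most $Q^2$. The group $\bG_{\mathrm{ad}}^\sigma$ is normal in $\Aut(T)$,
with index dividing $2f$.

On the cocharacter lattice of a $\sigma$-stable maximal torus $\bS$, the map
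$\sigma$ acts as $Q\theta$, where $\theta$ is an isometry of finite order.
The order of $\bS^\sigma$ is the value at $Q$ of the characteristic
polynomial of $\theta$. We say that a subgroup $X \le T$ \emph{$D$-contains}
$\bS$ if it contains the image of a subgroup of index at most $D$ in
$\bS^\sigma$.

\begin{lemma}
There is a bounded integer $D$ with the following property. Let $T$ be a
non-abelian finite simple group, let $X \le T$ be a $\pi$-subgroup, and let
$\alpha \in \Aut(T)$ be a $\pi$-element. Suppose that
\begin{equation}
[\Cent_T(\alpha^m):\Cent_T(\alpha^m) \cap X] \le C^m
\quad\text{for all $m \ge 1$}.
\label{e:cent}
\end{equation}
Then for each integer $\ell_0$, one of the following holds.
\begin{enumerate}
\item[(a)] $T$ has a faithful linear representation, over some algebraically
closed field, whose dimension is bounded in terms of $d$, $C$, and $\ell_0$.
\item[(b)] $T$ is classical of rank at least $5$ in characteristic
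$\ell > \ell_0$, and $X$ $D$-contains a maximal torus.
\end{enumerate}
\label{l:cases}
\end{lemma}

\begin{proof}
Sporadic groups and groups of Lie type of bounded rank satisfy (a). Suppose
that $T = A_k$ with $k \ge 7$, so that $\alpha \in S_k$. Let $m$ be the length
of the longest cycle of $\alpha$. Then $\alpha^m$ centralizes a copy of
$A_m$, so $|A_m|_{\pi'} \le C^m$. Since $(m!)_\pi \le (d!)^m$, this bounds
$m$. Now $\alpha^{m!} = 1$, so \eqref{e:cent} bounds $|A_k|_{\pi'}$ and hence
$k$.

It remains to take $T$ classical of rank $r \ge 5$, and either to bound $r$
or to prove (b). Let $\alpha^{2f} = su$ be the Jordan decomposition in
$\bG_{\mathrm{ad}}^\sigma$, and let $j$ be the order of $u$. Lift $s$ to
$\tilde{s} \in \bG$ and let $\bL = \Cent_\bG(\tilde{s})$. This group is
$\sigma$-stable and reductive of maximal rank, and it is connected by
Steinberg's theorem. It contains the unique unipotent lift of $u$. The image
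of $\bL^\sigma$ in $T$ centralizes $\alpha^{2fj} = s^j$. Therefore the
preimage of $X$ in $\bL^\sigma$ has index at most $C^{2fj}$, and
\begin{equation}
|\bL^\sigma|_{\pi'} \le Q^2C^{2fj} \le Q^J,
\qquad\text{where } J = 2+2j\log_2 C.
\label{e:levi}
\end{equation}

We claim that $j$ is bounded. If $j > 1$, then $\ell \le d$, because $\alpha$
is a $\pi$-element. The simple components of $\bL$ are classical. Let $\rho$
be their largest rank. Their natural representations have dimension at most
$2\rho+1$, so $j \le d(2\rho+1)$. The order of $\bL^\sigma$ is divisible by
the number of points of a component of rank $\rho$ over an extension of
$\F_Q$. If $\rho \ge \rho_0$, then Lemma~\ref{l:arith} and \eqref{e:levi}
give
$$\rho^2/16 \le 2+2d(2\rho+1)\log_2 C.$$
So $\rho$, $j$, and $J$ are all bounded.

Let $\bS$ be a $\sigma$-stable maximal torus of $\bL$. It contains
$\tilde{s}$. The order of $\bS^\sigma$ is a product of values $\Phi_k(Q)$,
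where the degrees of the polynomials $\Phi_k$ have sum $r$. We have
$\Phi_k(Q) \ge (Q-1)^{\deg \Phi_k}$ and $k \le 4^{\deg \Phi_k}$. Since
$\Phi_k(Q)$ divides $\ell^{fk}-1$, Lemma~\ref{l:arith} gives
$$\Phi_k(Q)_{\pi'} \ge
  \left(\frac{\ell^f-1}{4f\ell^{d!}}\right)^{\deg \Phi_k}.$$
There is a bounded $f_0$, independent of $\ell$, such that the fraction is at
least $Q^{1/2}$ when $f \ge f_0$. In that case \eqref{e:levi} gives
$r \le 2J$.

Suppose instead that $f < f_0$. Then $C^{2fj}$ is at most a bounded integer
$D$, which does not depend on $\ell_0$, and $X$ $D$-contains $\bS$. If
$\ell > \ell_0$, this is (b).

In the last case $\ell \le \ell_0$, and we allow bounds to depend on
$\ell_0$. Then $Q$ is bounded, and by \eqref{e:levi} so are the prime
divisors of $|\bS^\sigma|$. Zsigmondy's theorem bounds each $k$ that occurs,
so $\theta$ has bounded order $t$. The map $\sigma^t$ is the $Q^t$-th power
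map on $\bS$, so $s^{Q^t-1} = 1$. Thus $\alpha$ has bounded order. Now
\eqref{e:cent} bounds $|T|_{\pi'}$, and Lemma~\ref{l:arith} bounds $r$.
\end{proof}

The next lemma will exclude case (b). It uses the commutator argument from
the Bieberbach--Frobenius proof of Jordan's theorem, which is uniform in the
dimension.

\begin{lemma}
Let $T$ be classical of rank at least $5$ in characteristic
$\ell > 300\,D!$. A subgroup $X \le T$ of order prime to $\ell$ can
$D$-contain at most one maximal torus. Such a torus is not normalized by
$\bG^\sigma$.
\label{l:torus}
\end{lemma}

\begin{proof}
Identify $\overline{\F}_\ell^\times$ with the prime-to-$\ell$ part of
$\Q/\Z$. Call a semisimple element of $\bG$ or $T$ \emph{small} if its
eigenvalues on the Lie algebra of $\bG$ all have representatives in
$[-1/100,1/100]$.

We first show that two small elements $x,y \in X$ commute. Since $|X|$ is
prime to $\ell$, its representation on the Lie algebra lifts to a faithful
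unitary representation with the corresponding eigenvalues. In the operator
norm, $x$ and $y$ are then within $1/4$ of the identity. Put $y_0 = y$ and
$y_{i+1} = xy_ix^{-1}y_i^{-1}$. Then
$$\|y_{i+1}-1\| \le 2\|x-1\|\,\|y_i-1\| \le \tfrac12\|y_i-1\|,$$
so some $y_i$ is trivial. If $x$ commutes with $y_{i+1}$, then it commutes
with $y_ixy_i^{-1}$, so the two have a common eigenbasis. Their eigenvalues
agree on each basis vector $\xi$, for otherwise $\xi$ would be orthogonal to
$y_i^{-1}\xi$. So $x$ commutes with $y_i$. By descending induction, $x$
commutes with $y$.

Suppose that $X$ $D$-contains $\bS$. The cocharacter lattice $\Lambda$ of
$\bS$ is spanned by the coroots, and
$\bS^\sigma = (\sigma-1)^{-1}\Lambda/\Lambda$. For each root $\gamma$, let
$$\lambda_\gamma = D!\,(\sigma-1)^{-1}\gamma^\vee.$$
These vectors represent a subset $A \subseteq \bS^\sigma$ whose image lies in
$X$. Since $\sigma$ is $Q$ times an isometry, every root $\delta$ satisfies
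$$|\delta(\lambda_\gamma)| \le \frac{3\,D!}{Q-1} \le \frac{1}{100}.$$
So the elements of $A$ are small. The vectors $\lambda_\gamma$ span
$\Lambda \otimes \R$, so the same inequality shows that no root is trivial on
$A$. Hence $\Cent_\bG(A)^\circ = \bS$.

Let $A' \subseteq \bS'$ arise in the same way from a second torus, and let
$x \in A'$. Then $x$ commutes with $A$ modulo the center, so it normalizes
$\bS$. If it permuted some $c > 1$ root spaces cyclically, then its
eigenvalues would include a coset of the subgroup of order $c$ in $\Q/\Z$.
This is impossible for a small element. So $x$ fixes every root and lies in
$\bS$. Thus $\bS \subseteq \Cent_\bG(A')^\circ = \bS'$, and the tori are
equal.

Finally, if $\bG^\sigma$ normalized $\bS$, then the image of $\bS^\sigma$
would be an abelian normal subgroup of $T$. It is non-trivial because $A$ is
not central, which contradicts simplicity.
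\end{proof}

For case (a) we need the theorem of Larsen and Pink \cite[Theorem~0.2]{LP}.
It says that a finite subgroup $X$ of $\GL_a$ in characteristic $\ell$ has
normal subgroups $X_3 \le X_2 \le X_1$ as follows. The index $[X:X_1]$ is
bounded in terms of $a$, the quotient $X_1/X_2$ is a product of simple groups
of Lie type in characteristic $\ell$, the quotient $X_2/X_3$ is abelian, and
$X_3$ is an $\ell$-group. (In characteristic zero, $X_1 = X_2$ and
$X_3 = 1$.) Collins \cite{Collins} gives an explicit bound on the index. We
write $X^e$ for the subgroup of $X$ generated by its $e$-th powers.

\begin{lemma}
There is an integer $e$, computable from $a$ and $d$, such that $X^e$ is
triangularizable for every finite $\pi$-subgroup $X$ of $\GL_a$ over an
algebraically closed field.
\label{l:tri}
\end{lemma}

\begin{proof}
The simple factors of $X_1/X_2$ are $\pi$-groups, so they have bounded order.
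Thus $X/X_2$ has bounded exponent. The group $X_3$ acts trivially on every
irreducible representation of $X_2$, so these representations have dimension
one. Hence $X_2$ is triangularizable.
\end{proof}

\section{Graphs}
\label{s:graphs}

Lemmas~\ref{l:core} and \ref{l:sparse} reduce Theorem~\ref{th:main} to the
following statement, in which no geometry remains.

\begin{theorem}
There is a computable function $B$ with the following property. Let a finite
group $G$ act vertex-transitively on a connected graph of valency at most
$d$, and let $H$ be the stabilizer of a vertex $v$. If $H$ contains a
$C$-sparse element, then the graph has at most $B(d,C)$ vertices.
\label{th:graph}
\end{theorem}

Theorem~\ref{th:graph} belongs with the Sims conjecture \cite{CPSS}, which
bounds $H$ when $G$ is faithful and primitive. Normal quotients and
stabilizers of balls are the usual tools in that subject; see also
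\cite{PPSS}, which treats composition factors of bounded rank.

For the next three lemmas, assume that $G$ acts faithfully and that $d \ge 2$.
Then $H$ is a $\pi$-group, since an element of prime order greater than $d$
that fixes a vertex also fixes its neighbors. Let $G_u^{[r]}$ be the pointwise
stabilizer of the ball of radius $r$ about a vertex $u$. Let $M$ be a normal
subgroup of $G$ with at most $b$ orbits on vertices, and put
$M_u^{[r]} = M \cap G_u^{[r]}$. Every ball of radius $b-1$ meets every
$M$-orbit.

\begin{lemma}
If $M$ is abelian, then $M_v^{[b]} = 1$. In general, if $M_v^{[r]} = 1$, then
$G_v^{[r+2b]} = 1$.
\label{l:ball}
\end{lemma}

\begin{proof}
An element of $G_v^{[b]}$ fixes a vertex in each $M$-orbit. If it also
centralizes $M$, then it is trivial. This proves the first claim.

The group $M$ is generated by the elements $g$ that move $v$ a distance less
than $2b$. To see this, join $v$ to any of its $M$-translates by a path, and
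approximate each vertex of the path by a translate of $v$ within distance
$b-1$. If $x \in G_v^{[r+2b]}$, then both $x$ and $gx^{-1}g^{-1}$ lie in
$G_v^{[r]}$. Their product lies in $M$, so it is trivial. Thus $x$
centralizes $M$, and $x = 1$.
\end{proof}

Now suppose that $M$ is a direct product of non-abelian simple groups, and
fix one factor $T$. Let $X(u,r)$ be the projection of $M_u^{[r]}$ to $T$.
Moving $u$ by an element of $M$ conjugates $X(u,r)$ by the projection of that
element. If $u'$ is equal or adjacent to $u$, then
$X(u,r+1) \le X(u',r)$.

\begin{lemma}
There is a vertex $u$ with $X(u,1) \ne T$.
\label{l:proper}
\end{lemma}

\begin{proof}
Since $T$ is perfect, if two subgroups of $M$ normalize each other and both
project onto $T$, then so does their intersection. Suppose that $r \ge 1$ and
that $X(u,r) = T$ for all $u$. If $u'$ is a neighbor of $u$, then $M_u^{[1]}$
and $M_{u'}^{[r]}$ normalize each other. So $M_u^{[1]} \cap M_{u'}^{[r]}$ is
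a normal subgroup of $M_u^{[1]}$ that projects onto $T$. The intersection of
these subgroups over all $u'$ is $M_u^{[r+1]}$, so $X(u,r+1) = T$. If the
lemma were false, this would hold for every $r$, contrary to faithfulness.
\end{proof}

\begin{lemma}
If $T$ has a faithful representation of dimension $a$ over an algebraically
closed field, then $X(v,r) = 1$ for some $r$ bounded in terms of $a$, $b$,
and $d$.
\label{l:depth}
\end{lemma}

\begin{proof}
Let $\tau$ be any representation of $T$, let $e \ge 1$, and let $\cA(u,r)$ be
the algebra spanned by $\tau(X(u,r)^e)$. The sum of its dimensions over
representatives $u$ of the $M$-orbits is non-increasing in $r$, and it is at
most $b(\dim \tau)^2$. So for any $r_0$ there is an $r$ with
$$r_0 \le r \le r_0+b(\dim \tau)^2$$
such that $\cA(u,r) = \cA(u,r+1)$ for all $u$. Then
$\cA(u,r) \subseteq \cA(u',r)$ for adjacent vertices, so $\cA = \cA(u,r)$ does
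not depend on $u$. It follows that $\cA$ is normalized by $T$. Thus
$$T_\cA = \{g \in T \mid \tau(g) \in \cA\}$$
is a normal subgroup of $T$ which contains every $X(u,r)^e$. We use this
construction three times.

First take $\tau$ to be the given representation $\tau_0$, and take $e$ to be
the integer $e_0$ supplied by Lemma~\ref{l:tri}. Then $\cA$ is
triangularizable, so $T_\cA$ is solvable and hence trivial. We obtain a
bounded $r_1$ such that every $X(u,r_1)$ has exponent dividing $e_0$.

Next take $\tau = \tau_0^{\otimes e_0} \oplus 1$, with $e = 1$ and
$r_0 = r_1$. The equation $\tau_0(g)^{e_0} = 1$ is a homogeneous linear
condition on $\tau(g)$, so $T_\cA$ has exponent dividing $e_0$. If $T_\cA$ is
trivial, we are done. Otherwise $T$ has exponent dividing $e_0$, so $|T|$ is
bounded.

In that case take $\tau$ to be the regular representation, with
$e = r_0 = 1$. Then $T_\cA = X(u,r)$ for all $u$. By Lemma~\ref{l:proper} it
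is a proper subgroup, so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:graph}]
We use induction on $d$. If $d \le 1$, there are at most two vertices, so let
$d \ge 2$. We may assume that $G$ acts faithfully. Let $h$ be the sparse
element. The graph has at most $C^{|H|}$ vertices, so it suffices to bound
$|H|$, and we may assume that $H \ne 1$.

The orbits of a normal subgroup of $G$ are the vertices of a connected
quotient graph of valency at most $d$. On this graph $h$ is still $C$-sparse.
Choose a normal subgroup which is maximal among those on whose orbits $H$
acts faithfully, and pass to its quotient. This does not change $H$, and the
quotient group acts faithfully. So we may assume that $H$ acts unfaithfully
on the set of orbits of every non-trivial normal subgroup.

Let $M$ be a minimal normal subgroup of $G$. Its quotient graph has strictly
smaller valency. Otherwise the neighbors of each vertex would lie in distinct
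$M$-orbits. An element of $H$ that preserved every $M$-orbit would then be
trivial by connectedness, contrary to our assumption. By induction, $M$ has at
most $b = B(d-1,C)$ orbits.

We claim that $M_v^{[r]} = 1$ for a bounded $r$. Given this,
Lemma~\ref{l:ball} shows that $H$ acts faithfully on a ball of bounded size,
and the theorem follows. The same lemma proves the claim if $M$ is abelian.
So let $M$ be a product of non-abelian simple groups, and let $T$ be any
factor. We must show that $X(v,r) = 1$ for a bounded $r$.

Write $X(u) = X(u,0)$. Let $k$ be the length of the orbit of $T$ under
conjugation by $h$, and let $\alpha$ be the automorphism of $T$ induced by
$h^k$. For $m \ge 1$, the element $h^{km}$ centralizes
$$P = \prod_{i=0}^{k-1} h^i\Cent_T(\alpha^m)h^{-i}.$$
So it fixes every vertex in the $P$-orbit of $v$. Since $h$ normalizes
$M \cap H$, the projection of $P \cap H$ to the $i$-th factor lies in
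$h^i(\Cent_T(\alpha^m) \cap X(v))h^{-i}$. Therefore
$$[\Cent_T(\alpha^m):\Cent_T(\alpha^m) \cap X(v)]^k
  \le [P:P \cap H] \le C^{km}.$$
This is \eqref{e:cent}. Apply Lemma~\ref{l:cases} with
$\ell_0 = 300\,(Dd^{b+1})!$. In case (a), Lemma~\ref{l:depth} proves the
claim.

In case (b), $X(v)$ $D$-contains a maximal torus. If $u$ is within distance
$b$ of $v$, then $X(v) \cap X(u)$ has index at most $d^b$ in $X(v)$. Every
vertex is an $M$-translate of such a $u$, so every $X(u)$ $Dd^b$-contains some
torus $\bS_u$. If $u'$ is adjacent to $u$, then $X(u')$ $Dd^{b+1}$-contains
both $\bS_u$ and $\bS_{u'}$. Since $\ell > d$, the group $X(u')$ has order
prime to $\ell$, and Lemma~\ref{l:torus} gives $\bS_u = \bS_{u'}$. So $\bS_u$
does not depend on $u$. By its uniqueness it is normalized by $\bG^\sigma$,
which contradicts Lemma~\ref{l:torus}. Thus case (b) does not occur.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

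\begin{proof}[Proof of Corollary~\ref{c:decide}]
The case $\dim U = 0$ is trivial. Otherwise, the data are defined over a
number field. By inverting a suitable integer, we can compute a smooth,
quasi-projective model of $U$ over which $\phi$ and $\psi$ are finite \'etale.
Choose an unramified prime of residue characteristic at least $5$ at which the
fiber is non-empty. Complete at this prime, and make an unramified extension
so that the fiber has a rational point. The model is connected because its
generic fiber is geometrically irreducible, and extension of scalars does not
change $N$.

Katz \cite{Katz} bounds the sum of the compactly supported Betti numbers of an
affine scheme explicitly, in terms of the number of variables and the number
and degrees of its equations. Cutting the special fiber into affine pieces and
using excision, we compute a value of $\beta$. This gives a number $B$ such
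that $N \le B$ or $N = \infty$.

Now compute the successive balls about $v$ in the graph $V$, by factoring
polynomials over finite extensions of $L$. They grow strictly until they
exhaust $V$. Within $B$ steps, either they stabilize and we have found $N$, or
they have more than $B$ vertices and $N$ is infinite.
\end{proof}

\section{Questions}
\label{s:questions}

\begin{question}
Is it decidable, in every transcendence degree, whether given finite-index
subfields of a function field over $\overline{\Q}$ intersect in a subfield of
finite index?
\end{question}

If they do, then the associated correspondence is \'etale on some model $U$,
obtained by shrinking a model of the intersection. So by
Corollary~\ref{c:decide}, the question is equivalent to deciding whether such
a model exists. We have no bound on the part of a given model that must be
removed.

\begin{question}
Does Theorem~\ref{th:main} hold for a smooth variety over $\F_q$, with no lift
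to characteristic zero?
\end{question}

The step that fails is Lemma~\ref{l:mink}, since an automorphism of order $p$
can act trivially on the tangent space at a fixed point.

\begin{question}
For fixed $d$, can $B(d,C)$ be taken to be a polynomial in $C$?
\end{question}

The first example in Section~\ref{s:intro} shows that the degree of such a
polynomial must grow with $d$. The answer would be yes if the exponent of a
vertex stabilizer in a finite, connected, vertex-transitive graph were bounded
in terms of the valency, as asked by Poto\v{c}nik and Spiga.

\end{document}
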